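\documentclass{amsart}
\usepackage{amssymb,amsthm,esint}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cW}{\mathcal W}
\newcommand{\ul}{\underline}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title[Two-phase problems without monotonicity formulas]{Existence and Lipschitz regularity for two-phase problems with sources, without monotonicity formulas}
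\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct Perron solutions of two-phase free boundary problems with right-hand side, for two unrelated uniformly elliptic operators in divergence form or fully nonlinear. Solutions are shown to be Lipschitz for linear nondivergence operators with H\"older coefficients and for isotropic operators, concave or not. Without isotropy this can fail, even if the two operators coincide.
\end{abstract}

\maketitle

\section{Introduction}

Fix a bounded Lipschitz domain $\Omega\subset\R^n$ and constants $0<\lambda\le\Lambda$, $K\ge1$, $\theta\in(0,1)$. Let $\cM^\pm$ be the Pucci operators with constants $\lambda,\Lambda$. We deal with equations $\cL v=f$, $|f|\le K$, of two types, with coefficients defined in $\R^n$.
\begin{itemize}
\item[(D)] $\cL v=\dv(A(x)\nabla v)$, with $A$ symmetric, $\lambda I\le A\le\Lambda I$, $[A]_{C^{0,\theta}}\le K$, and $f$ measurable. Inequalities are meant in the weak sense.
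\item[(N)] $\cL v=E(D^2v,\nabla v,x)$, with $E$ and $f$ continuous, $E(0,0,x)=0$ and
$$E(M,p,x)-E(M',p',x)\le\cM^+(M-M')+K|p-p'|.$$
Inequalities are meant in the viscosity sense.
\end{itemize}
Given two such equations, not necessarily of the same type, we study
\begin{equation}\label{fb}
\begin{cases}
\cL_1u=f_1&\text{in }\Omega^+(u)=\{u>0\},\\
\cL_2u=f_2\chi_{\{u<0\}}&\text{in }\Omega^-(u)=\{u\le0\}^\circ,\\
u_\nu^+=G(u_\nu^-,x,\nu)&\text{on }F(u)=\p\{u>0\}\cap\Omega.
\end{cases}
\end{equation}
We assume that $G(\beta,x,\nu)$ is continuous on $[0,\infty)\times\ol\Omega\times S^{n-1}$ and nondecreasing in $\beta$. Writing $\ul G(\beta)$, $\ol G(\beta)$ for its minimum and maximum in $(x,\nu)$, we also assume
\begin{equation}\label{G}
\ul G(0)>0,\qquad \ul G(\beta)\to\infty\quad\text{as }\beta\to\infty.
\end{equation}

De Silva, Ferrari and Salsa \cite{DFS} solved the Dirichlet problem for \eqref{fb} when $\cL_1=\cL_2$ is of type (D), extending the work of Caffarelli \cite{C3}. Their proof rests on the monotonicity formulas of \cite{ACF,MP}. Our aim is to obtain existence and optimal regularity where no such formula is available. We begin with the notion of solution.

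For $\alpha,\beta\ge0$ and $|\nu|=1$ let $U_{\alpha,\beta,\nu}(x)=\alpha\langle x,\nu\rangle^+-\beta\langle x,\nu\rangle^-$. We write $w\succeq U$ at $x_0$ if $w(x_0)=0$ and $w(x)\ge U(x-x_0)+o(|x-x_0|)$. The relation $w\preceq U$ is defined likewise.

\begin{defn}\label{weak}
A function $w\in C(\Omega)$ is a \emph{supersolution} if $\cL_1w\le f_1$ in $\{w>0\}$, $\cL_2w\le f_2$ in $\{w<0\}$, and
\begin{equation}\label{sup}
w\succeq U_{\alpha,\beta,\nu}\text{ at }x_0\ \Longrightarrow\ \alpha\le G(\beta,x_0,\nu).
\end{equation}
It is a \emph{subsolution} if the two differential inequalities are reversed and
\begin{equation}\label{sub}
w\preceq U_{\alpha,\beta,\nu}\text{ at }x_0,\text{ with }\beta>0\text{ or }x_0\in F(w)\ \Longrightarrow\ \alpha\ge G(\beta,x_0,\nu).
\end{equation}
It is a \emph{weak solution} of \eqref{fb} if it is both.
\end{defn}

In Section \ref{s:asy} we show that weak solutions have the linear expansions at regular points required in \cite[Definition 1.1]{DFS}, and that they vanish quadratically at their zeros in $\Omega^-(u)$. For type (D) the latter gives the second line of \eqref{fb} in the weak sense. For type (N) it is the meaning we give to that line on $\{u=0\}$.

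\begin{defn}
Let $\mathcal S$ be the class of supersolutions in $C(\ol\Omega)$. Let $\mathcal F$ be the class of $w\in C(\ol\Omega)$ which satisfy the same differential inequalities and, at each $x_0\in F(w)$, one of the following:
\begin{itemize}
\item[(i)] $w(x)=o(|x-x_0|)$;
\item[(ii)] $x_0$ lies on the boundary of a ball contained in $\{w\le0\}$, with outer normal $\nu$, and $w\preceq U_{\alpha,\beta,\nu}$ at $x_0$ for some $\alpha<G(\beta,x_0,\nu)$.
\end{itemize}
\end{defn}

Thus $\mathcal F$ is the admissible class of \cite{C3,DFS}. Given $\phi\in C(\p\Omega)$, a \emph{minorant} is any subsolution $\ul u\in C(\ol\Omega)$ with $\ul u\le\phi$ on $\p\Omega$. This includes the minorants of \cite{DFS} (Remark \ref{classes}). A minorant which is negative in $\Omega$ always exists (Section \ref{s:plus}).

Our first result is the existence theorem.

\begin{thm}\label{main}
Let $\phi\in C(\p\Omega)$, let $\ul u$ be a minorant, and let $\mathcal C$ be either $\mathcal F$ or $\mathcal S$. Then
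$$\cW=\{w\in\mathcal C:\ w\ge\ul u\text{ in }\ol\Omega,\ w\ge\phi\text{ on }\p\Omega\}$$
is not empty, and $u=\inf_{\cW}w$ is a weak solution of \eqref{fb} of class $C^{0,\gamma}_{loc}(\Omega)$. If $x_0\in F(u)$, $r\le r_0$ and $\ul u\le0$ in $\ol B_r(x_0)\subset\Omega$, then $\sup_{B_r(x_0)}u\ge cr$. Here $\gamma,c,r_0>0$ are universal.

Moreover $u\in C(\ol\Omega)$ and $u=\phi$ on $\p\Omega$ in each of these cases:
\begin{itemize}
\item[(a)] $\ul u$ and some member of $\cW$ are equal to $\phi$ on $\p\Omega$;
\item[(b)] $\Omega$ has an exterior tangent ball at every boundary point;
\item[(c)] $\beta/C\le G(\beta,x,\nu)\le C(1+\beta)$ for some constant $C$.
\end{itemize}
\end{thm}

Take $\mathcal C=\mathcal S$ and a negative minorant. In cases (b) and (c) we find that every continuous datum has a least weak solution, whose positive part is non-degenerate. No barrier has to be assumed.

The second result gives the optimal regularity, with no further condition on $G$.

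\begin{thm}\label{lip}
Let $\cL_1,\cL_2$ be of type (N). Assume that $H_i(M,x):=E_i(M,0,x)$ is positively homogeneous of degree one in $M$, and that
\begin{equation}\label{hol}
|H_i(M,x)-H_i(M,y)|\le K|x-y|^\theta|M|,\qquad i=1,2.
\end{equation}
Assume also that for each $x$ there is a matrix $S$, with $|S|,|S^{-1}|\le K$, such that
\begin{equation}\label{refl}
H_1(S^TMS,x)\le H_2(S^TRMRS,x)
\end{equation}
for all symmetric $M$ and all reflections $R=I-2e\otimes e$, $|e|=1$. Then every bounded weak solution $u$, in particular that of Theorem \ref{main}, is Lipschitz in each $\Omega'\Subset\Omega$. The Lipschitz constant depends only on universal quantities, $\sup|u|$ and $\dist(\Omega',\p\Omega)$.
\end{thm}

Condition \eqref{refl} holds with $S=A(x)^{-1/2}$ in the following cases.
\begin{itemize}
\item[1.] $\cL_1v=\cL_2v=\tr(A(x)D^2v)+b(x)\cdot\nabla v$.
\item[2.] $H_1=H_2$ is a function of $x$ and of the eigenvalues of $A(x)^{1/2}MA(x)^{1/2}$. No convexity or concavity is needed.
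\item[3.] $H_1$ is concave in $M$ and $H_2(M,x)=-H_1(-M,x)$. Here $A(x)$ is a supergradient of $H_1(\cdot,x)$ at $0$, so that $H_1\le\tr(A(x)\,\cdot)\le H_2$.
\end{itemize}
It cannot be replaced by $H_1=H_2$.

\begin{thm}\label{ex}
Let $\Omega=B_1\subset\R^3$. There are a positively one-homogeneous operator $H(M)$, with ellipticity constants arbitrarily close to $1$, and a function $G(\beta,x)$ satisfying our assumptions and (c), such that \eqref{fb} with $\cL_1=\cL_2=H(D^2\cdot)$ and $f_1=f_2=0$ has a weak solution which is not Lipschitz near the origin.
\end{thm}

That solution is the one given by Theorem \ref{main} when it serves as its own minorant and $\mathcal C=\mathcal S$.

Let us compare with earlier work. Theorem 1.3 of \cite{DFS} corresponds to case (a) of Theorem \ref{main}, with $\mathcal C=\mathcal F$, $\cL_1=\cL_2$ of type (D), and $G$ Lipschitz and strictly increasing. Hypothesis (a) and the unboundedness of $G$ are used there tacitly (see Lemmas 3.4 and 4.2 of that paper). They cannot both be omitted: if $G\le m$, the problem for $u''=0$ on $(0,1)$ has no solution with $u(0)=-1$, $u(1)=m$.

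Wang \cite{W} and, with sources, Salsa, Tulone and Verzini \cite{STV} constructed Lipschitz solutions for the concave operators of case 3, independent of $x$ and $\nabla u$. The survey \cite[Section 2.1]{FLS} lists existence as open for nonconcave operators, and already for case 1. The closest result to Theorem \ref{main} is due to Beck, De Silva and Savin \cite{BDS}, who prove existence for two different fully nonlinear operators, in the setting of equations $E(D^2u)=0$. What Theorem \ref{main} adds is sources of arbitrary sign, dependence on $x$ and $\nabla u$, and divergence form or mixed pairs. The one-phase problem for general $E(D^2u,\nabla u,x)$ was solved by Carducci and Velichkov \cite{CV}.

Lipschitz bounds without a monotonicity formula were proved by De Silva and Savin \cite{DS} for asymptotically linear $G$, and by Caffarelli, De Silva and Savin \cite{CDS} in the plane. Theorem \ref{lip} restricts neither $G$ nor $n$. It is observed in \cite{CDS} that the bound fails for two \emph{different} operators when $n\ge3$.

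Two questions are not settled here. We do not estimate $\mathcal H^{n-1}(F(u))$ for the new operators. Also, the function $G$ of Theorem \ref{ex} is not continuous in $x$ uniformly in $\beta$, so we do not know whether solutions are Lipschitz for a single anisotropic operator and a general Lipschitz $G$.

The scheme of the existence proof is that of \cite{C3,DFS}, combined with Ishii's form of Perron's method \cite{I}. Replacement by solutions of obstacle problems comes from \cite{DFS}. Compactness is supplied by a density alternative between the phases; compare the H\"older estimate in \cite{DS}. The main new tool is the inequality
$$u^+(x)\,u^-(y)\le C|x-y|^2,$$
which takes the place of the monotonicity formula. We prove it by the doubling method of Ishii and Lions \cite{IL}. Two-point estimates for logarithms, tested along mirror directions, appear in another context in \cite{AC}.

Section \ref{s:pre} collects barriers and standard facts. Sections \ref{s:plus} and \ref{s:nd} treat $u^+$, Section \ref{s:fb} the free boundary condition, Section \ref{s:minus} the negative phase, and Section \ref{s:bd} the boundary values. Together they prove Theorem \ref{main}. Section \ref{s:asy} relates Definition \ref{weak} to that of \cite{DFS}. Theorems \ref{lip} and \ref{ex} are proved in the last two sections.

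A constant is called universal if it depends only on $n,\lambda,\Lambda,K,\theta,\ul G,\ol G$.

\section{Preliminaries}\label{s:pre}

{\bf Notation.} Set $\cP=\cL$ for type (D), and $\cP v=\cM^+(D^2v)+K|\nabla v|$ for type (N). Thus $-\cP(-v)\le\cL v\le\cP v$. We write $\cP_i$ when $\cL=\cL_i$.

We use the following standard facts. See \cite{GT,HKM} for type (D) and \cite{CC,CKLS,K1} for type (N).

The minimum of two supersolutions of $\cL v=f$ is a supersolution. Solutions, and viscosity supersolutions, are stable under locally uniform limits. If $v\ge0$ is continuous and $\cP v\ge-K$ in $\{v>0\}$, then $\cP v\ge-K$ everywhere. In a bounded open set with the uniform exterior cone property, the Dirichlet problem for $\cP h=-K$ is solvable for continuous data and obeys the comparison principle. There are universal $p,C>0$ such that, for $r\le1$ and $k\ge0$,
\begin{align}
\Big(\fint_{B_r}v^p\Big)^{1/p}&\le C\big(\inf_{B_r}v+kr^2\big)&&\text{if }v\ge0,\ \cP(-v)\ge-k\text{ in }B_{2r},\label{wh}\\
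\sup_{B_{r/2}}v&\le C\Big(\fint_{B_r}(v^+)^p\Big)^{1/p}+Ckr^2&&\text{if }\cP v\ge-k\text{ in }B_r.\label{lm}
\end{align}
For type (N), \eqref{lm} extends to upper semicontinuous $v$ by sup-convolution. These inequalities imply the Harnack inequality and interior H\"older estimates.

\begin{rem}\label{classes}
If $w\succeq U_{\alpha',\beta',\nu'}$ and $w\preceq U_{\alpha,\beta,\nu}$ at $x_0$, with $\alpha'>0$, then $\nu'=\nu$, $\alpha'\le\alpha$ and $\beta'\ge\beta$. Hence $\mathcal F\subset\mathcal S$. For the same reason a minorant in the sense of \cite{DFS} satisfies \eqref{sub} on its free boundary. Near its other zeros it satisfies $\ul u\le0$ and $\cL_2\ul u\ge-K$, so \eqref{wh} rules out $\beta>0$ in \eqref{sub}.
\end{rem}

\begin{lem}\label{obst}
Let $D$ be open and bounded, and let $\psi\le w$ be bounded continuous functions in $D$ with $\cL w\le f$. There is $v\in C(D)$ with $\psi\le v\le w$ and $\cL v\le f$, such that $\cL v=f$ in $\{v>\psi\}$ and in every open set where $\cL\psi\ge f$.
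\end{lem}

\begin{proof}
For type (D), subtract a particular solution to reduce to $f=0$. The statement then lists the properties of the balayage of a continuous function \cite[Chapter 8]{HKM}.

For type (N) we argue as in \cite{I,K2}. Let $v$ be the infimum of all continuous supersolutions $s\ge\psi$. It is upper semicontinuous and, by Lindel\"of's theorem, the limit of a decreasing sequence $s_k$ of them.

It is a subsolution at any $x_0$ with $v(x_0)>\psi(x_0)$. Otherwise a smooth strict supersolution $\varphi$ touches $v$ strictly from above at $x_0$. For a small ball $B$ around $x_0$, small $\delta$ and large $k$, we have $\varphi-\delta>\psi$ in $B$ and $\varphi-\delta>s_k$ on $\p B$. Replacing $s_k$ by $\min\{s_k,\varphi-\delta\}$ in $B$ contradicts the definition of $v$. Where $v=\psi$, a test function above $v$ is also one for $\psi$.

It remains to prove lower semicontinuity; then $\cL v\le f$ by Dini's theorem and stability. Let $m_r=\inf_{B_r(x_0)}v$ and $m=\lim_{r\to0}m_r\ge\psi(x_0)$. Apply \eqref{wh} to $s_k-m_{2r}$ and let $k\to\infty$. This shows that $\fint_{B_r(x_0)}(v-m_{2r})^p\to0$ as $r\to0$. For $\eps>0$ we have $\psi<m+\eps$ near $x_0$, hence $\cP(v-m-\eps)^+\ge-K$ there. By \eqref{lm}, $v(x_0)\le m+\eps$.
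\end{proof}

Let $q(y)=(|y|^{-\mu}-1)/\mu$ with $\mu=n\Lambda/\lambda$. Then $\cM^-(D^2q)>0$ for $y\ne0$, and $q=0$, $|\nabla q|=1$ on $\p B_1$. Fix $\kappa\in(0,1/2]$ and let $T_{z,r}=\{\kappa r\le|x-z|\le2r\}$. Constants below may depend on $\kappa$, which is $1/2$ except in Section \ref{s:bd}.

\begin{lem}\label{rad}
For every operator $\cL$ and $r\le r_0$ there are functions $q_{z,r}$ on $T_{z,r}$, jointly continuous in $(x,z)$, with these properties.
\begin{itemize}
\item[(i)] $\tilde q(y)=q_{z,r}(z+ry)/r$ vanishes on $\p B_1$, and $\|\tilde q-q\|_{C^1}\le Cr^\theta$ in each of the annuli $\{\kappa\le|y|\le1\}$, $\{1\le|y|\le2\}$.
\item[(ii)] Off $\p B_r(z)$, $\cL(tq_{z,r})\ge c_0t/r$ and $\cL(-tq_{z,r})\le-c_0t/r$ for $t>0$.
\end{itemize}
For type (N), $q_{z,r}$ is smooth. For type (D), $\cL q_{z,r}$ is bounded off $\p B_r(z)$.
\end{lem}

\begin{proof}
For type (N) take $\tilde q=q$. For type (D) solve
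$$\dv(A(z+ry)\nabla\tilde q)=\tr(A(z)D^2q)$$
in each annulus, with $\tilde q=q$ on its boundary. This gives (ii). The difference $\tilde q-q$ solves the equation with right-hand side $\dv((A(z)-A(z+ry))\nabla q)$. So (i) follows from the global $C^{1,\theta}$ estimate \cite[Theorems 8.33, 8.34]{GT}. Continuity in $z$ follows from compactness and uniqueness.
\end{proof}

Let $q^i$ be the function $q_{z,r}$ for $\cL_i$. The \emph{lower} and \emph{upper barriers} with center $z$, radius $r$ and coefficients $a,b$ are
$$\ul V=a(q^1)^+-b(q^2)^-,\qquad \ol V=-a(q^2)^++b(q^1)^-.$$
At $y\in\p B_r(z)$, with $e=(z-y)/r$, they agree to first order with $U_{a',b',e}$ and $U_{b',a',-e}$ respectively, where $a'=a(1+O(r^\theta))$ and $b'=b(1+O(r^\theta))$. We reduce $r_0$ so that these factors and $\tilde q/q$ lie in $[1/2,2]$, and so that $Kr_0<c_0\min\{1,\ul G(0)/4\}$.

A barrier is \emph{strict} in $D\subset\Omega$ if $a,b>Kr/c_0$ and, at each $y\in D\cap\p B_r(z)$,
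$$a'>G(b',y,e)\quad\text{for }\ul V,\qquad b'<G(a',y,-e)\quad\text{for }\ol V.$$
If $a=0$ and the other conditions on $\ol V$ hold, we extend $\ol V$ by zero to $B_r(z)$ and call it a \emph{one-phase barrier}. Strict upper barriers and one-phase barriers satisfy in $D$ the conditions defining $\mathcal F$.

\begin{lem}\label{slide}
Let $D\subset\Omega$ be open and let $w\in C(\ol D)$ be a supersolution in $D$. Let $\ul V_t$, $0\le t\le1$, be lower barriers, strict in $D$, with the same $r,a,b$ and with centers $z_t$ moving along a segment. Put $T_t=T_{z_t,r}$. Suppose that $\ul V_0<w$ in $\ol D\cap T_0$, and that $\ul V_t<w$ on $(\p D\cap T_t)\cup(\ol D\cap\p T_t)$ for all $t$. Then $\ul V_1<w$ in $\ol D\cap T_1$. The symmetric statement holds for subsolutions and strict upper barriers.
\end{lem}

\begin{proof}
Otherwise, at a first time $t>0$, $\ul V_t$ touches $w$ from below at a point of $D$ interior to $T_t$. If the common value is not zero, Lemma \ref{rad}(ii) contradicts the definition of viscosity supersolution, or the strong maximum principle for type (D). If it is zero, \eqref{sup} is violated. In the symmetric case \eqref{sub} applies because $a'>0$.
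\end{proof}

We shall estimate $w^+$ and $w^-$ under the following respective hypotheses, assumed in an open set $\Omega'\subset\Omega$. A weak solution satisfies both.
\begin{itemize}
\item[(H$^+$)] $w$ is a supersolution and $\cL_1w=f_1$ in $\{w>0\}$.
\item[(H$^-$)] $w$ is upper semicontinuous and satisfies \eqref{sub}; $w^+$ is continuous and $\cL_1w\ge f_1$ in $\{w>0\}$; $w$ is a continuous solution of $\cL_2w=f_2$ in $\{w<0\}$; and $w^-$ is the limit of a nondecreasing sequence of continuous functions $v_k\ge0$ with $\cP_2v_k\ge-K$.
\end{itemize}

\begin{lem}\label{slope}
There is a universal nondecreasing function $\Gamma$ with the following property. Assume {\rm(H$^\pm$)}. Let $d\le r_0$, $\ol B_{2d}(x)\subset\Omega'$, $w^\pm>0$ in $B_d(x)$, and $w(y)=0$ for some $y\in\p B_d(x)$. Then
$$w^\pm(x)\le d\,\Gamma(s),\qquad s:=d^{-1}\sup_{B_{2d}(x)}w^\mp.$$
In case {\rm(H$^-$)}, if $w\le0$ near $y$, then $w^-(x)\le Cd^2$.
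\end{lem}

\begin{proof}
We may assume $|w(x)|\ge C_1d^2$ with $C_1$ large. By the Harnack inequality, $|w|\ge c|w(x)|$ in $\ol B_{d/2}(x)$. Take barriers with center $x$, radius $d$ and coefficients
$$a=c'|w(x)|/d,\qquad b=C(s+1).$$
Both exceed $Kd/c_0$. Compare in each of the two annuli, using Lemma \ref{rad}(ii). We get $w\ge\ul V$ in case (H$^+$) and $w\le\ol V$ in case (H$^-$). The free boundary condition at $y$ gives $a/2\le\ol G(2b)$ or $\ul G(a/2)\le2b$, respectively. By \eqref{G}, $a$ is bounded in terms of $s$. If $w\le0$ near $y$, then \eqref{sub} applies with $\alpha=0$ and gives $\ul G(a/2)\le0$, which is absurd.
\end{proof}

\section{H\"older regularity of $u^+$}\label{s:plus}

Lemma \ref{slope} bounds one phase wherever the other grows at most linearly. The next lemma covers the remaining case.

\begin{lem}\label{alt}
Let $v_1,v_2$ be continuous in $B_R$, $R\le1$, with $0\le v_i\le m$ and $v_1v_2=0$. Assume that each satisfies $\cP v_i\ge-K$ for some operator. Then for every $r\le R$,
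$$\sup_{B_r}v_1\le C(m+K)(r/R)^\gamma\quad\text{or}\quad\sup_{B_r}v_2\le C(m+K)\,r/R,$$
with $C,\gamma>0$ universal.
\end{lem}

\begin{proof}
By scaling let $R=1$, and put $B^j=B_{2^{-j}}$. Call $j\ge1$ \emph{thin} if $|\{v_2>0\}\cap B^j|<\delta|B^j|$, and \emph{thick} otherwise. By \eqref{lm} we can fix $\delta$ so that, for thin $j$,
$$\sup_{B^{j+1}}v_2\le\tfrac13\sup_{B^j}v_2+CK4^{-j}.$$
For thick $j$, $v_1$ vanishes on a fraction $\delta$ of $B^j$. Applying \eqref{wh} to $\sup_{B^{j-1}}v_1-v_1$ we get, with $0<c\le1/2$,
$$\sup_{B^j}v_1\le(1-c)\sup_{B^{j-1}}v_1+CK4^{-j}.$$
The sequences $a_j=\sup_{B^j}v_1+12CK4^{-j}$ and $b_j=\sup_{B^j}v_2+12CK4^{-j}$ decrease. Moreover $a_j\le(1-c)a_{j-1}$ for thick $j$, and $b_{j+1}\le b_j/3$ for thin $j$. If at least $k/3$ of the indices $1,\dots,k$ are thick, then $a_{k+1}\le(1-c)^{k/3}a_0$. Otherwise $b_{k+1}\le3^{-2k/3}b_0\le2^{-k}b_0$.
\end{proof}

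\begin{prop}\label{holder}
If $w$ is bounded and satisfies {\rm(H$^\pm$)} in $\Omega'$, then $w^\pm\in C^{0,\gamma}_{loc}(\Omega')$, with $\gamma\in(0,1)$ universal. The norm on a compact set depends only on universal quantities, $\sup|w|$ and the distance to $\p\Omega'$.
\end{prop}

\begin{proof}
Let $x$ lie in the compact set, with $w^\pm(x)>0$. Suppose that the distance $d$ from $x$ to the relatively closed set $\{w^\pm=0\}$ is small, and let $y$ be a nearest point. Then $w(y)=0$, since $w$ (in case (H$^+$)) or $w^+$ (in case (H$^-$)) is continuous. Apply Lemma \ref{alt} at $y$, with $r=3d$, to the pair $(w^+,w^-)$, respectively to all the pairs $(v_k,w^+)$. Either $w^\pm(x)\le Cd^\gamma$, or $w^\mp\le Cd$ in $B_{2d}(x)$. In the second case $w^\pm(x)\le\Gamma(C)d$ by Lemma \ref{slope}. Thus $w^\pm(x)\le Cd^\gamma$ in both cases. The interior H\"older estimates in the phase give the conclusion, after reducing $\gamma$.
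\end{proof}

From here to the end of Section \ref{s:bd}, $\cW$ and $u$ are as in Theorem \ref{main}. Let $h_1,h_2$ solve $\cP_ih_i=-K$ in $\Omega$, with $h_1=\phi^+$ and $h_2=\phi^-$ on $\p\Omega$. They are positive in $\Omega$, so $h_1\in\mathcal F$ and $-h_2$ is a minorant. By comparison, $\ul u^+\le h_1$, and $w^-\le h_2$ for every $w\in\cW$. Hence $h_1\in\cW$ and
\begin{equation}\label{trap}
-h_2\le u\le h_1.
\end{equation}

\begin{lem}\label{paste}
Let $w\in\cW$, let $D\subset\R^n$ be open, and let $V\in C(D\cap\ol\Omega)$ satisfy in $D\cap\Omega$ the conditions defining $\mathcal C$. Assume that $V\ge\ul u$, that $V\ge\phi$ on $D\cap\p\Omega$, and that the closure of $\{V<w\}$ lies in $D$. Then $\min\{w,V\}$, extended by $w$, belongs to $\cW$. In particular $\cW$ is closed under finite minima.
\end{lem}

\begin{proof}
Only the free boundary condition for $w^*=\min\{w,V\}$ in $D$ needs checking. At $x_0\in F(w^*)$, each of $w,V$ is either positive or has $x_0$ on its free boundary, and at least one vanishes. For $\mathcal C=\mathcal S$, a lower bound for $w^*$ is a lower bound for that one, so \eqref{sup} holds. For $\mathcal C=\mathcal F$, if a function vanishing at $x_0$ satisfies (ii), so does $w^*$. Otherwise $w^*$ satisfies (i).
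\end{proof}

By Lindel\"of's theorem there are $w_k\in\cW$, $w_k\le h_1$, decreasing pointwise to $u$. So $u$ is upper semicontinuous, and for $Z$ compact and $V$ continuous,
\begin{equation}\label{dini}
u<V\text{ on }Z\ \Longrightarrow\ w_k<V\text{ on }Z\text{ for large }k.
\end{equation}

\begin{lem}\label{repl}
For every $w\in\cW$ and $\Omega'\Subset\Omega$ there is $\tilde w\in\cW$, $\tilde w\le w$, satisfying {\rm(H$^+$)} in $\Omega'$.
\end{lem}

\begin{proof}
Take $\eta\in C_c^\infty(\Omega)$ with $0\le\eta\le1$ and $\eta=1$ in $\Omega'$. Let $v$ be given by Lemma \ref{obst} for $\cL_1,f_1$ in $D=\Omega^+(w)$, with $\psi=\max\{\ul u,(1-\eta)w\}$. Set $\tilde w=v$ in $D$ and $\tilde w=w$ elsewhere. Since $0\le\psi\le v\le w$, the function $\tilde w$ is continuous, lies above $\ul u$, and equals $w$ near $\p\Omega$.

We have $\cL_1v=f_1$ in $\{v>(1-\eta)w\}$. Indeed, at a point of this set either $v>\psi$, or $\psi=\ul u>0$ in a neighborhood.

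Let $x_0\in F(\tilde w)$. If $x_0\notin D$, then $x_0\in F(w)$. The condition at $x_0$ passes to $\tilde w$, because $\tilde w\le w$ and $|\tilde w|\le|w|$. If $x_0\in D$, then $v(x_0)=0$ and $\eta(x_0)=1$. Hence $(1-\eta)w\le C\rho^2$ in $B_\rho(x_0)$ for small $\rho$, and $\cP_1(v-C\rho^2)^+\ge-K$ there. Apply \eqref{wh} to $v$ and \eqref{lm} to $(v-C\rho^2)^+$. We obtain $v=O(|x-x_0|^2)$, which is condition (i). Thus $\tilde w\in\cW$.
\end{proof}

\begin{cor}\label{uplus}
$u^+\in C^{0,\gamma}_{loc}(\Omega)$, and $\cL_1u=f_1$ in $\Omega^+(u)$.
\end{cor}

\begin{proof}
We have $u\le\tilde w_k\le w_k$. By Proposition \ref{holder} the functions $\tilde w_k^+$ are bounded in $C^{0,\gamma}_{loc}(\Omega')$. So they converge to $u^+$ locally uniformly in $\Omega'$, and the equation passes to the limit.
\end{proof}

\section{On the non-degeneracy of $u^+$}\label{s:nd}

\begin{lem}\label{nd}
There is a universal $c_1>0$ with the following property. If $\rho\le r_0$, and $\ul u\le0$, $u\le c_1\rho$ in $\ol B_{2\rho}(z)\subset\Omega$, then some $w\in\cW$ is nonpositive in $B_\rho(z)$.
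\end{lem}

\begin{proof}
Let $\ol V$ be the one-phase barrier with center $z$, radius $\rho$ and $b=\ul G(0)/4$. Then $\ol V\ge0\ge\ul u$, and $\ol V\ge2c_1\rho$ on $\p B_{2\rho}(z)$ for a universal $c_1$. We conclude by \eqref{dini} and Lemma \ref{paste}.
\end{proof}

The conclusion is incompatible with $z\in F(u)$. This proves the lower bound in Theorem \ref{main}.

\section{The function $u$ satisfies the free boundary condition}\label{s:fb}

The argument of this section does not use the continuity of $u^-$.

\begin{lem}\label{fbc}
The function $u$ satisfies \eqref{sup} and \eqref{sub}.
\end{lem}

\begin{proof}
We work at $x_0=0$ and start with a computation. Given $|e|=1$, $0<a<a_0$ and $b>b_0\ge0$, let $U=U_{a_0,b_0,e}$ and
$$W_t(y)=a\,q^+(y-(1+t)e)-b\,q^-(y-(1+t)e).$$
With $s=\langle y,e\rangle$ we have $q(y-e)\le((1-s)^{-\mu}-1)/\mu=s+O(s^2)$, and the inequality is strict if $s=0$, $y\ne0$. Hence $W_0<U$ in $\ol B_\eps\setminus\{0\}$ for small $\eps$. Since $W_t$ is strictly decreasing in $t$ near $t=0$, there is $\tau\in(0,\eps)$ such that
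\begin{equation}\label{W}
W_t<U\ \text{ on }\p B_\eps\text{ for }|t|\le\tau,\qquad W_\tau<U\ \text{ in }\ol B_\eps.
\end{equation}
Let $\ul V_t,\ol V_t$ be the barriers with center $(1+t)re$, radius $r$ and coefficients $a,b$. As $r\to0$, $\ul V_t(ry)/r$ and $-\ol V_t(ry)/r$ converge to $W_t(y)$, uniformly for $|y|\le\eps$, $|t|\le\tau$. In $B_{\eps r}$ the inner normals of their zero spheres are $e+O(\eps)$.

\emph{Proof of \eqref{sup}.} Suppose $u\succeq U_{\alpha,\beta,\nu}$ with $\alpha>G(\beta,0,\nu)$. Take $(a_0,b_0,e)=(\alpha,\beta,\nu)$ and $a,b$ with $a>G(b,0,\nu)$. For $\eps$ small and then $r$ small, the $\ul V_t$ are strict in $B_{\eps r}$. By \eqref{W}, $\ul V_t<u$ on $\p B_{\eps r}$ and $\ul V_\tau<u$ in $\ol B_{\eps r}$. Lemma \ref{slide} gives $w(0)>\ul V_{-\tau}(0)>0$ for every $w\in\cW$. This contradicts $u(0)=0$.

\emph{Proof of \eqref{sub}.} Suppose $u\preceq U_{\alpha,\beta,\nu}$ with $\alpha<G(\beta,0,\nu)$. Take $(a_0,b_0,e)=(\beta,\alpha,-\nu)$, so that $U=-U_{\alpha,\beta,\nu}$.

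Let first $\beta>0$. Since $\ul u\le u$ is a subsolution, $\ul u(0)<0$. Choose $a,b$ with $b<G(a,0,\nu)$. For $\eps$ small and then $r$ small, $\ol V_{-\tau}$ is strict and above $\ul u$ in $B_{\eps r}$, and $\ol V_{-\tau}>u$ on $\p B_{\eps r}$. By \eqref{dini} and Lemma \ref{paste}, $u(0)\le\ol V_{-\tau}(0)<0$, a contradiction.

Let now $\beta=0$ and $0\in F(u)$. Then $0\notin F(\ul u)$, so $\ul u\le0$ near $0$. Take $a=0$ and $\alpha<b<G(0,0,\nu)$. The computation above still gives $W_0<U$ in $\ol B_\eps\setminus\ol B_1(e)$. Hence $W_{-\tau}<U$ on $\p B_\eps\cap\{s\le\eps^2/4\}$ for small $\tau$. For $\eps$ small and then $r$ small, $\ol V_{-\tau}$ is a one-phase barrier in $B_{\eps r}$, and it exceeds $u$ on the corresponding closed part of $\p B_{\eps r}$.

If $z$ is in the rest of $\p B_{\eps r}$ and $\rho=\eps^2r/8$, then $\ol B_{2\rho}(z)\subset\{\langle x,\nu\rangle\le0\}$. So $u\le o(r)$ in this ball, and Lemma \ref{nd} applies. Taking a finite minimum, we find $w\in\cW$ with $w\le\ol V_{-\tau}$ near $\p B_{\eps r}$. By Lemma \ref{paste}, $u\le\ol V_{-\tau}=0$ near the origin. This contradicts $0\in F(u)$.
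\end{proof}

\section{The function $u$ is H\"older continuous}\label{s:minus}

\begin{lem}
In the open set $\{u<0\}\cap\Omega$, $u$ is a continuous solution of $\cL_2u=f_2$.
\end{lem}

\begin{proof}
Let $\ol B_{2\rho}(z)$ lie in this set. By \eqref{dini}, $w_k<0$ on it for large $k$. Take $\eta\in C_c^\infty(B_{2\rho}(z))$ with $0\le\eta\le1$ and $\eta=1$ in $B_\rho(z)$. Apply Lemma \ref{obst} for $\cL_2,f_2$ in $B_{2\rho}(z)$, with $\psi=\eta\ul u+(1-\eta)w_k$. The resulting function $\hat w_k$ is negative, and extended by $w_k$ it belongs to $\cW$. Thus $u\le\hat w_k\le w_k$. In $B_\rho(z)$, $\psi=\ul u<0$ is a subsolution, so $\cL_2\hat w_k=f_2$ there. By interior estimates, $\hat w_k\to u$ locally uniformly in $B_\rho(z)$.
\end{proof}

Together with Corollary \ref{uplus} and Lemma \ref{fbc}, this shows that $u$ satisfies (H$^-$), with $v_k=w_k^-$. Proposition \ref{holder} now yields the following.

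\begin{cor}
$u\in C^{0,\gamma}_{loc}(\Omega)$, and $u$ is a weak solution of \eqref{fb}.
\end{cor}

\section{The function $u$ attains the boundary data}\label{s:bd}

The next lemma completes the proof of Theorem \ref{main}.

\begin{lem}
In each of the cases (a), (b), (c), $u$ is continuous at every $x_0\in\p\Omega$, and $u(x_0)=\phi(x_0)$.
\end{lem}

\begin{proof}
Case (a) is immediate, and \eqref{trap} settles the points with $\phi(x_0)=0$. Let $m=|\phi(x_0)|>0$, and fix $R_0$ with $\phi/\phi(x_0)>1/2$ on $\p\Omega\cap B_{R_0}(x_0)$. Let $h=h_2$ if $\phi(x_0)>0$ and $h=h_1$ otherwise. Thus $h(x_0)=0$.

\emph{Step 1.} We find $\kappa$, $r\le r_0$, $a,b\ge1$ and a segment $z_t$, $0\le t\le1$, such that, for all $t$ and $i=1,2$:
\begin{itemize}
\item[(1)] $\ol B_{2r}(z_t)\subset B_{R_0}(x_0)$, the balls $\ol B_{\kappa r}(z_t)$ and $\ol B_{2r}(z_0)$ do not meet $\ol\Omega$, and $x_0\in B_r(z_1)$;
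\item[(2)] $a(q^i_{z_t,r})^+\le m/2$ in $\ol\Omega\cap T_{z_t,r}$, and $b(q^i_{z_t,r})^->h$ on $\ol\Omega\cap\p B_{2r}(z_t)$;
\item[(3)] $a/2>\ol G(2b)$ and $2b<\ul G(a/2)$.
\end{itemize}

In case (b), let the unit vector $e$ point from $x_0$ to the center of an exterior ball. Fix $\kappa=1/2$ and $r$ small. Choose $b$ large enough for (2), and then $a$ large enough for (3). Let the centers be $x_0+se$, with $s$ going from $3r$ to $r-\eps$. Their distance from $\Omega$ is $s$, so $(q^i)^+\le C\eps$ in $\ol\Omega$. It suffices to take $\eps$ small.

In case (c), since $\Omega$ is Lipschitz there are $e,\kappa$ with $\dist(x_0+se,\Omega)>2\kappa s$ for small $s>0$. Let $s$ go from $r/\kappa$ to $r/2$, and take
$$a=cm/r,\qquad b=1+Cr^{-1}\sup_{\ol\Omega\cap B_{Cr}(x_0)}h.$$
Then (1) and (2) hold for small $r$. So does (3), because $b=o(a)$ as $r\to0$.

\emph{Step 2.} By (3), the barriers with these parameters are strict in $\Omega$. We apply Lemma \ref{slide} with $D=\Omega$.

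Let $\phi(x_0)>0$ and $w\in\cW$. Then $\ul V_t\le m/2<w$ on $\p\Omega$, and $\ul V_t<-h_2\le w$ on the outer spheres. Hence $w>\ul V_1$. So all $w\in\cW$ are positive in $\ol\Omega\cap\ol B_\rho(x_0)$, for some $\rho<R_0$ independent of $w$.

Let $\phi(x_0)<0$. Then $\ol V_t>\phi\ge\ul u$ on $\p\Omega$, and $\ol V_t>h_1\ge\ul u$ on the outer spheres. Hence $\ol V_1>\ul u$. By Lemma \ref{paste}, $w_0=\min\{h_1,\ol V_1\}$ extends to a member of $\cW$. It is negative in $\ol\Omega\cap\ol B_\rho(x_0)$ for some $\rho<R_0$.

\emph{Step 3.} Take $\zeta\in C_c(B_\rho(x_0))$ with $0\le\zeta\le1=\zeta(x_0)$. Let $g_i$ solve $\cP_ig_i=-K$ in $\Omega\cap B_\rho(x_0)$, with $g_i=-\zeta|\phi|$ on $\p\Omega$ and $g_i=0$ on $\p B_\rho(x_0)$.

If $\phi(x_0)>0$, comparison gives $-w\le g_1$ for all $w\in\cW$. Thus $-g_1\le u\le h_1$ near $x_0$. If $\phi(x_0)<0$, comparison gives $\ul u\le g_2$, and Lemma \ref{paste} applies to $w_0$ and the negative function $V=\min\{w_0,g_2\}$. Thus $-h_2\le u\le g_2$ near $x_0$. In both cases the two bounds are continuous and equal $\phi(x_0)$ at $x_0$.
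\end{proof}

\section{Asymptotic developments at regular points}\label{s:asy}

In this section $u$ is any weak solution. We check that it has the properties required in \cite[Definition 1.1]{DFS}.

\begin{lem}\label{core}
Let $d=\dist(\cdot,\{u=0\})$. Near each zero of $u$ in $\Omega^-(u)$ we have $|u|\le Cd^2$. Moreover $\cP_2u\ge-C$ in $\Omega^-(u)$. If $\cL_2$ is of type (D), then $\cL_2u=f_2\chi_{\{u<0\}}$ weakly in $\Omega^-(u)$.
\end{lem}

\begin{proof}
The first claim follows from the last part of Lemma \ref{slope}. For type (N), a test function touching $u$ from above at such a zero has null gradient and Hessian at least $-2CI$. This gives the second claim.

For type (D), interior estimates give $|\nabla u|\le Cd$ locally in $\Omega^-(u)$. Test the equation in $\{u<0\}$ with $\zeta\min\{1,(d/\eps-1)^+\}$, where $\zeta\in C_c^\infty(\Omega^-(u))$. The term containing $\nabla d$ is bounded by $C|\{0<d<2\eps\}\cap\supp\zeta|$, which tends to $0$ with $\eps$. Since $\nabla u=0$ on $\{u=0\}\cap\Omega^-(u)$, the equation follows.
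\end{proof}

The next proof adapts the classical argument of \cite[Lemma 11.17]{CS} to solutions not known to be Lipschitz.

\begin{prop}
Let $0\in F(u)$ lie on the boundary of a ball $B$ contained in $\Omega^+(u)$ (resp.\ $\Omega^-(u)$). Let $\nu$ be the inner (resp.\ outer) normal of $B$ at $0$. Then there are $\alpha,\beta\ge0$ such that $u\succeq U_{\alpha,\beta,\nu}$ and $\alpha\le G(\beta,0,\nu)$ (resp.\ $u\preceq U_{\alpha,\beta,\nu}$ and $\alpha\ge G(\beta,0,\nu)$). Moreover $u=U_{\alpha,\beta,\nu}+o(|x|)$ in each region $\{|\langle x,\nu\rangle|\ge\delta|x|\}$, $\delta>0$.
\end{prop}

\begin{proof}
Let $(v,v')=(u^+,u^-)$ in the first case and $(v,v')=(u^-,u^+)$ in the second. Shrink $B$ to a small ball $B_R(Re)$. Let $Q$ be the positive part of $q_{Re,R}$ for the operator governing $v$, and $Q'$ the negative part of $q_{Re,R}$ for the other operator. Normalize both to have slope $1$ at $0$. Set
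$$a_\rho=\inf_{B_\rho\cap B}v/Q,\qquad b_\rho=\sup_{B_\rho\setminus\ol B}v'/Q'.$$
By comparison in the outer annulus, $b_\rho<\infty$. As $\rho\downarrow0$, $a_\rho\uparrow a$ and $b_\rho\downarrow b$. Since $v-v'\succeq U_{a_\rho,b_\rho,e}$, we have $a_\rho\le G(b_\rho,0,\nu)$, respectively $b_\rho\ge G(a_\rho,0,\nu)$. Hence $a<\infty$. All claims but the last follow, with $(\alpha,\beta)=(a,b)$, respectively $(b,a)$.

Let $h=v-a_\rho Q$ and $D=B$, or $h=b_\rho Q'-v'$ and $D=\R^n\setminus\ol B$. By Lemmas \ref{rad} and \ref{core}, $h\ge0$ and $\cP(-h)\ge-C$ in $D\cap B_\rho$, with $C$ independent of $\rho$. Suppose that for some $\delta>0$ and a sequence $\rho\to0$,
$$|\{h\ge\delta\rho\}\cap D\cap B_{\rho/2}|\ge\delta\rho^n.$$
Apply \eqref{wh} along a chain of balls. For small $\rho$ we get $h\ge c(\delta)\rho$ at the points of $D\cap B_{\rho/2}$ at distance at least $\rho/16$ from $\p B$. Next use Lemma \ref{rad} in balls of radius $\rho/8$ tangent to $\p B$. This gives $h\ge c(\delta)\dist(\cdot,\p B)$ in $D\cap B_{\rho/16}$. Then $a_{\rho/16}\ge a_\rho+c(\delta)$ or $b_{\rho/16}\le b_\rho-c(\delta)$, which is impossible for small $\rho$.

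So $v_\rho(x)=v(\rho x)/\rho\to a\langle x,e\rangle^+$ locally in measure in $\{\langle x,e\rangle>0\}$. Likewise $v'_\rho\to b\langle x,e\rangle^-$ in the opposite half-space. By the Harnack inequality and interior estimates, the first convergence is locally uniform. If $b=0$, then $v'=o(|x|)$ and we are done.

If $b>0$, then $v_\rho\to a\langle x,e\rangle^+$ in measure in all of $B_1$, because $vv'=0$. Let $S(\rho)=\sup_{B_\rho}v$. Applying \eqref{lm} to $v-(a+1)\rho$ we get $S(\rho/2)\le S(\rho)/4+C\rho$ for small $\rho$. Hence $S(\rho)=O(\rho)$. The functions $u(\rho x)/\rho$ are therefore locally bounded, and they solve problems with the same universal constants. By Proposition \ref{holder} they converge locally uniformly.
\end{proof}

\section{Lipschitz regularity of weak solutions}

The following estimate is our substitute for the monotonicity formula.

\begin{prop}\label{prod}
Let $H_1(M,x)$, $H_2(M,x)$ be uniformly elliptic, positively one-homogeneous in $M$, and satisfy \eqref{hol}. Assume that $H_1(M,0)\le H_2(RMR,0)$ for all $M$ and all reflections $R$. Let $u_1,u_2\ge0$ satisfy $u_1u_2=0$, $\|u_i\|_{C^{0,\gamma}(\ol B_1)}\le1$, and
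\begin{align*}
H_1(D^2u_1,x)&\ge-K(1+|\nabla u_1|)&&\text{in }\{u_1>0\},\\
H_2(-D^2u_2,x)&\le K(1+|\nabla u_2|)&&\text{in }\{u_2>0\}.
\end{align*}
Then $u_1(0)u_2(y)\le L^2|y|^2$ in $B_1$, with $L=L(n,\lambda,\Lambda,K,\theta,\gamma)$.
\end{prop}

\begin{proof}
Let $\sigma=\gamma\theta/4$ and $\omega(t)=t-t^{1+\sigma}/4$. On $(0,2]$ we have $1/2\le\omega'\le1$ and $4\omega''\le-\sigma t^{\sigma-1}$. It suffices to show that, for $L$ large,
$$m:=\max_{\ol B_1\times\ol B_1}\Big(\sqrt{u_1(x)u_2(y)}-L\omega(|x-y|)-|x|^2\Big)\le0.$$
Suppose that $m>0$, and let it be attained at $(x,y)$. Then $P:=\sqrt{u_1(x)u_2(y)}>0$, so $u_1(y)=u_2(x)=0$ and $r:=|x-y|>0$. It follows that
\begin{equation}\label{size}
u_1(x),\,u_2(y)\le r^\gamma,\qquad Lr/2+|x|^2\le P\le\min\{1,r^\gamma\}.
\end{equation}
In particular $r\le2/L$ and $|x|,|y|\le2r^{\gamma/2}<1$.

Let $\Psi(x,y)=L\omega(|x-y|)+|x|^2+m$ and $e=(x-y)/r$. At the maximum point,
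$$\Psi=P,\qquad p_1:=\nabla_x\Psi=L\omega'(r)e+2x,\qquad p_2:=\nabla_y\Psi=-L\omega'(r)e,$$
and $\log u_1(x)+\log u_2(y)-2\log\Psi(x,y)$ has a local maximum. The theorem of sums \cite[Theorem 3.2]{CIL} provides, for any $\eps>0$, matrices $Z_1,Z_2$ such that $(2p_i/P,Z_i)$ is in the closed superjet of $\log u_i$ at $x$, respectively $y$, and
$$\begin{pmatrix}Z_1&0\\0&Z_2\end{pmatrix}\le\frac2PD^2\Psi-\frac2{P^2}\nabla\Psi\otimes\nabla\Psi+\eps I.$$
Take $\eps=2/P$ and set $X_i=\frac P2Z_i+\frac2Pp_i\otimes p_i$. Then $\frac{2u_i}P(p_i,X_i)$ is in the closed superjet of $u_i$. By \eqref{size}, $P/u_1(x)=u_2(y)/P\le2r^{\gamma-1}/L$, and the same bound holds for $P/u_2(y)$. Also $|p_i|\le L+2$. By homogeneity,
\begin{equation}\label{eqs}
H_1(X_1,x)\ge-CLr^{\gamma-1},\qquad H_2(-X_2,y)\le CLr^{\gamma-1}.
\end{equation}

Since $2s^2+2t^2-(s+t)^2=(s-t)^2$, the matrix inequality reads
\begin{equation}\label{key}
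\begin{split}
X_1\xi\cdot\xi+X_2\eta\cdot\eta\le{}&L\omega''(r)\,(e\cdot(\xi-\eta))^2+\frac{L\omega'(r)}r|(\xi-\eta)^\perp|^2\\
&+\frac{(p_1\cdot\xi-p_2\cdot\eta)^2}P+3|\xi|^2+|\eta|^2
\end{split}
\end{equation}
for all $\xi,\eta\in\R^n$, where $\perp$ denotes the component orthogonal to $e$. Taking $\eta=0$ or $\xi=0$ and using \eqref{size}, we get $X_i\le(CL/r)I$. By \eqref{eqs}, $\cM^+(X_i)\ge-CL/r$. Therefore
\begin{equation}\label{norm}
|X_i|\le CL/r.
\end{equation}

Now take $\eta=R\xi$ with $R=I-2e\otimes e$. Both large positive terms in \eqref{key} disappear: $(\xi-\eta)^\perp=0$, and
$$p_1\cdot\xi-p_2\cdot\eta=L\omega'(r)\,e\cdot(\xi+\eta)+2x\cdot\xi=2x\cdot\xi.$$
Since $|x|^2\le P$, we obtain
\begin{equation}\label{gain}
X_1+RX_2R\le-\sigma Lr^{\sigma-1}e\otimes e+8I.
\end{equation}
We use in turn \eqref{eqs}, then \eqref{hol} with \eqref{norm}, then the reflection hypothesis, and finally \eqref{gain}:
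\begin{align*}
-CLr^{\gamma-1}&\le H_1(X_1,x)-H_2(-X_2,y)\\
&\le H_1(X_1,0)-H_2(-X_2,0)+CLr^{2\sigma-1}\\
&\le H_1(X_1,0)-H_1(-RX_2R,0)+CLr^{2\sigma-1}\\
&\le-\lambda\sigma Lr^{\sigma-1}+8n\Lambda+CLr^{2\sigma-1}.
\end{align*}
Divide by $Lr^{\sigma-1}$. As $2\sigma\le\gamma\le1$, we get $\lambda\sigma\le Cr^\sigma\le C(2/L)^\sigma$. This is false for $L$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lip}]
By Proposition \ref{holder}, $u\in C^{0,\gamma}_{loc}(\Omega)$. Fix $\Omega'\Subset\Omega''\Subset\Omega$ and $x_0\in\Omega''$, and let $S$ be the matrix of \eqref{refl} at $x_0$. Change variables by $x=x_0+\rho S^{-1}\xi$, with $\rho$ small, and divide $u^\pm$ by a large constant. Both choices are independent of $x_0$. Proposition \ref{prod} applies to the operators $H_i(S^TMS,x_0+\rho S^{-1}\xi)$, whose structural constants are universal. Since $u$ is bounded, we conclude that
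$$u^+(x)\,u^-(y)\le C|x-y|^2\qquad\text{for all }x,y\in\Omega''.$$

Let $x\in\Omega'$, $u(x)\ne0$, with $d=\dist(x,\{u=0\})$ small, and let $s$ be as in Lemma \ref{slope}. If $s\le1$, then $|u(x)|\le\Gamma(1)d$. If $s>1$, the last inequality gives $|u(x)|\le Cd$. Thus $|u|$ grows at most linearly away from its zero set. Under \eqref{hol}, solutions of $\cL_iv=f_i$ satisfy
$$|\nabla v(x)|\le C\big(r^{-1}\sup_{B_r(x)}|v|+r\big),\qquad r\le1,$$
by the interior $C^{1,\alpha}$ estimate \cite{CC,S}. Applying this in each phase, with the Harnack inequality in $B_d(x)$, we obtain the Lipschitz bound.
\end{proof}

\section{A solution which is not Lipschitz}

We build an odd homogeneous function of degree less than one, and then an operator which annihilates its Hessians.

\begin{proof}[Proof of Theorem \ref{ex}]
\emph{Step 1: the function.} Write $x=(x',x_3)$, let $\varphi$ be the argument of $x_1+ix_2$, and set
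$$z=\frac{x_1+ix_2}{|x|+x_3},\qquad w(x)=(3|x|+x_3)\operatorname{Re}z^3.$$
Off the half-line $\{x'=0,\ x_3\le0\}$, $w$ is harmonic and one-homogeneous. On $\{x_3=0\}$ it equals $3|x'|\cos3\varphi$. For $x\in S^2$ we have $D^2w(x)x=0$. A computation in the stereographic coordinate $z$ shows that the tangential part of $D^2w(x)$ is $24\operatorname{Re}(z\,dz^2)$. So for $x\ne\pm e_3$, the matrix $D^2w(x)$ has kernel $\R x$ and two opposite nonzero eigenvalues.

Let $\Sigma_\eps=\{x_3>-3\eps|x'|\cos3\varphi\}$. The cone $-\Sigma_\eps$ is the complement of $\ol\Sigma_\eps$. Fix a smooth $\chi\ge0$ on $S^2$, $\chi\not\equiv0$, with compact support in $\{0<x_3<1\}$. Let $g$ be the first Dirichlet eigenfunction of $-\Delta_{S^2}-s\chi$ in $\Sigma_\eps\cap S^2$, with $g(e_3)=1$, and write its eigenvalue as $\ell(\ell+1)$, $\ell>0$. Then $v=|x|^\ell g(x/|x|)$ satisfies $\Delta v=-s\chi g$ on $\Sigma_\eps\cap S^2$.

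For $\eps=s=0$ we have $\ell=1$ and $v=x_3$. Pull the problem back to the hemisphere. Since the eigenvalue is simple, the implicit function theorem shows that $\ell$ and $g\in C^{3,\alpha}$ depend smoothly on $(\eps,s)$. At $(0,0)$ we have $\p_s\ell<0$. Also $\p_\eps\ell=0$, since $\Sigma_\eps$ and $\Sigma_{-\eps}$ are congruent. Thus $\p_\eps v$ is harmonic and one-homogeneous in $\{x_3>0\}$, with boundary values $3|x'|\cos3\varphi$. It therefore differs from $w$ by a multiple of $x_3$.

Take $\eps=\delta^2$ and $s=\delta^3$, with $\delta$ small. Then $\ell=1-c\delta^3+O(\delta^4)<1$. On $\Sigma_\eps\cap S^2$ we have $\nabla v=e_3+O(\delta^2)$ and
\begin{equation}\label{hess}
Y:=\delta^{-2}D^2v=D^2w+O(\delta)\ \text{ in }C^1,\qquad\tr Y=-\delta\chi g.
\end{equation}
Extend $v$ by zero, and set $u(x)=v(x)-v(-x)$.

\emph{Step 2: the operator.} Let $N=Y/|Y|$ where $Y\ne0$, with $|\cdot|$ the Euclidean norm. Let $\mathcal N$ be the set of all matrices $\pm N(x)$. By \eqref{hess}, $|\tr|\le C\delta$ on $\mathcal N$. We claim that the trace is $C\delta$-Lipschitz on $\mathcal N$. It suffices to compare $N(x)$, for $x\in\supp\chi$, with the matrices $\pm N(y)$ lying within a small fixed distance of it.

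For such pairs, the sign is $+$ and $y$ is close to $x$. To see this, take sequences with $\delta\to0$, $x\to x_*$, $y\to y_*$ and
$$\pm N(y)\to N_*:=D^2w(x_*)/|D^2w(x_*)|.$$
If $y_*\ne e_3$, then $N_*=\pm D^2w(y_*)/|D^2w(y_*)|$. Comparing kernels gives $y_*=x_*$, because $-x_*$ is in the open lower hemisphere. Hence the sign is $+$. If $y_*=e_3$, we use Euler's identity $D^2v(y)y=(\ell-1)\nabla v(y)$. It shows in the limit that $e_3$ is an eigenvector of $N_*$. This is impossible, as $e_3$ is neither parallel nor orthogonal to $x_*$.

Near $\supp\chi$ the map $D^2w/|D^2w|$ is an immersion, since the point is recovered smoothly from the kernel. By \eqref{hess}, $|N(x)-N(y)|\ge c|x-y|$ for $y$ close to $x$, while $|\tr N(x)-\tr N(y)|\le C\delta|x-y|$. This proves the claim.

Extend $\tr|_{\mathcal N}$ to a function $\eta$ on the unit sphere of symmetric matrices, with $|\eta|\le C\delta$ and Lipschitz constant at most $C\delta$. Define
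$$H(M)=\tr M-|M|\,\eta(M/|M|),\qquad H(0)=0.$$
This operator is positively one-homogeneous and has ellipticity constants $1\pm C\delta$. It vanishes on $\mathcal N$, so $H(D^2u)=0$ in $\{u\ne0\}$.

\emph{Step 3: the free boundary condition.} On $\p\Sigma_\eps\setminus\{0\}$ the slopes $a(x)=|\nabla u^+|$ and $b(x)=|\nabla u^-|$ are positive, by Hopf's lemma. Extend them to positive continuous functions on $\R^3\setminus\{0\}$, homogeneous of degree $\ell-1<0$. Choose $c>0$ with $c(1+b)\le a$ in $\ol B_1\setminus\{0\}$, and set
$$G(\beta,x)=c(1+\beta)+\big(a(x)-c(1+b(x))\big)\min\Big\{1,\Big(\frac{2\beta}{b(x)}-1\Big)^+\Big\}.$$
The second term vanishes unless $\beta>b(x)/2$. Since $b(x)\to\infty$ as $x\to0$, $G$ extends continuously to $x=0$. It is increasing in $\beta$ and satisfies \eqref{G} and (c). As $G(b(x),x)=a(x)$, the free boundary condition holds classically off the origin. At the origin, \eqref{sup} and \eqref{sub} are void, because neither $u^-$ nor $u^+$ is $O(|x|)$. Hence $u$ is a weak solution, and it is not Lipschitz.
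\end{proof}

\end{document}
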